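\documentclass[10pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[margin=2.2cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\rv}{rv}
\DeclareMathOperator{\RV}{RV}
\newcommand{\perf}{\mathrm{perf}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathscr{L}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\STVF}{\texttt{STVF}}
\newcommand{\NTP}{\mathrm{NTP}_2}
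\newcommand{\step}[2]{\medskip\noindent\underline{Step #1}: \emph{#2}}

\title{Relative Quantifier Elimination for Separably Tame Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that separably tame valued fields, in equal or mixed characteristic and of any imperfection degree, resplendently eliminate field quantifiers down to the residue field and the value group. Neither Kaplansky's hypothesis nor an angular component is needed. Besides the parameterized $\lambda$-functions, the language has symbols that send a polynomial to the Galois set of its unramified roots, viewed as an imaginary of the residue field. Relative to $\RV$, such symbols can be omitted exactly for Kaplansky fields, which recovers a theorem of Soto Moreno. In general they cannot be replaced by predicates for roots of polynomials. We deduce an Ax-Kochen-Ershov principle in mixed characteristic and a classification of types by non-abelian cohomology, and we show that a tame field is $\NTP$ if and only if its residue field is.
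\end{abstract}
\maketitle

\section{Introduction}

Eliminating field quantifiers is the usual way of describing the definable sets of a henselian valued field. The results closest to ours are the following:
\begin{itemize}
\item the eliminations in characteristic $0$ of Pas, Basarab and Flenner, cf.~\cite{pas,bas,fle};
\item those of Kuhlmann and of Halevi and Hason for algebraically maximal Kaplansky fields, cf.~\cite{k94,hh}, and that of Hong for separably closed valued fields, cf.~\cite{hong};
\item Soto Moreno's resplendent elimination for separable-algebraically maximal Kaplansky fields of equal characteristic, with an angular component and the parameterized $\lambda$-functions, cf.~\cite{sm};
\item Anscombe and Boissonneau's reduction, for separably tame fields with \emph{finite} residue field, to formulas asserting that an equation in one variable has a solution, cf.~\cite{ab};
\item Jahnke, Ketelsen and Vermeulen's elimination for a class of mixed characteristic fields that includes the tame ones, down to the value group and the \emph{ring} $\OO/(p)$, cf.~\cite{jkv}.
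\end{itemize}
An elimination for tame fields, with other additional predicates, was claimed in the preprint \cite{qt}. To our knowledge it has not been published, and we do not use it.

This article treats all separably tame fields. The embedding lemmas known for this class, due to Kuhlmann \cite{k16}, Kuhlmann and Pal \cite{kp} and Anscombe \cite{ans}, require a (separably) defectless base field. Quantifier elimination calls for an arbitrary base, and we determine the exact obstruction over such a base.

Let $f$ be a polynomial over a henselian field $M$. Its roots in the maximal unramified extension of $M$ form a finite set on which the absolute Galois group of the residue field acts. Given a tuple $P$ of polynomials in two variables, colour each pair $(y,z)$ of roots by the leading terms of $P(y,z)$, or by their residues. We write $\tau(f;P)$ and $\tau^0(f;P)$ for the resulting isomorphism types. The first is an imaginary of the leading term structure $R(M)$, and the second is an imaginary of the residue field. For example, in $\F_p(\!(t^{\Q})\!)$ the value $\tau^0(Y^p-Y-c;\,Y'-Y)$ records the constant coefficient of $c$.

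Let $\STVF$ be the theory of non-trivially valued separably tame fields of a given characteristic, residue characteristic and Ershov degree. Our main theorems are the following.

\begin{theorem}[Embedding Lemma, cf.~Theorem \ref{emb}]
Let $M,N\models\STVF$, with $N$ being $|M|^+$-saturated. Let $M|F$ be separable, let $\iota:F\to N$ be a separable embedding, and let $\sigma:R(M)\to R(N)$ be an embedding. Then $\iota$ extends to a separable embedding $M\to N$ inducing $\sigma$ if and only if $\sigma_*\tau(f;P)$ embeds in $\tau(\iota f;\iota P)$ for all $f,P$ over $F$.
\end{theorem}

\begin{theorem}[cf.~Theorem \ref{qe}]\label{intro-qe}
The theory $\STVF$ resplendently eliminates field quantifiers down to the residue field and the value group, in a language with the $\lambda$-functions and the maps $\tau^0$. It also does so down to the leading term structure, with $\tau$ in place of $\tau^0$.
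\end{theorem}

Here \emph{resplendently} means that the elimination survives any expansion of the sorts other than the field sort. The new symbols are necessary. The maps $\tau$ can be omitted if and only if the field is Kaplansky (Corollary \ref{kapl}), so the hypothesis of \cite{sm} is optimal for the language used there. Quantifiers over roots of polynomials, which suffice for finite residue fields, do not suffice in general (Proposition \ref{roots}). Moreover, for tame fields every possible value of the obstruction occurs (Theorem \ref{class}). These results have the following consequence.

\begin{theorem}[cf.~Theorem \ref{ntp}]\label{intro-ntp}
A tame valued field is $\NTP$ if and only if its residue field is $\NTP$. The valued field $\F_q(\!(t^{\Q})\!)$ is inp-minimal.
\end{theorem}

In residue characteristic $0$ this transfer is due to Chernikov \cite{che}. As far as we know it was open for $\F_p(\!(t^{\Q})\!)$. We prove Theorem \ref{intro-ntp} for perfect fields only, and we say nothing about fields such as $\F_p(\!(t)\!)$, which are not separably tame.

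Several ideas are borrowed. The maps $\tau$ are in the spirit of Galois stratification \cite{fj}, and imaginaries of the residue field replace an angular component in \cite{acgz}. In the proof of the Embedding Lemma, Step 2 is the new one; it adapts the classical construction of a generic Galois extension from the regular representation. Steps 3 and 4 follow \cite{k16}, and the passage to perfect hulls in Step 5 comes from \cite{kp}. Theorem \ref{class} extends the description of purely wild extensions by complements of wild inertia in \cite{kpr}.

Section 2 collects the algebraic background and defines the languages. Section 3 proves the Embedding Lemma. Section 4 derives the elimination and shows that it is sharp. Section 5 contains the transfer principles.

\section{Preliminaries}

For a valued field $(K,v)$ we write $\OO_K$, $vK$ and $Kv$ for the valuation ring, the value group and the residue field. The residue map $\res$ is extended by $0$ outside $\OO_K$, and $p$ is the characteristic exponent of $Kv$. We denote by $K^h\subseteq K^u\subseteq K^t\subseteq K^s\subseteq K^a$ the henselization, its maximal unramified and maximal tame extensions, and the separable and algebraic closures. The perfect hull is $K^{\perf}$. If $K$ is henselian, we identify $\Gal(K^u|K)$ with $\Gal(Kv)$, and $W(K)=\Gal(K^s|K^t)$ is the wild inertia group, a pro-$p$ group.

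Let $\rv:K\to\RV(K)=K^\times/(1+\mathfrak m)\cup\{0\}$ be the leading term map. The \emph{leading term structure} $R(K)$ consists of the field $Kv$, the ordered group $vK$, and the exact sequence
\[1\to Kv^\times\to\RV(K)^\times\to vK\to0.\]
A field embedding $\iota$ \emph{induces} an embedding $\sigma$ of leading term structures if $\rv\circ\,\iota=\sigma\circ\rv$ on the domain of $\iota$.

\subsection{Separability}

Let $M$ have characteristic $p$. For $n\ge0$, the \emph{parameterized $\lambda$-functions} are defined by
\[b=\sum_{m\in\{0,\dots,p-1\}^n}\lambda_{n,m}(a,b)^p\,a^m\]
when $a$ is a $p$-independent $n$-tuple and $b\in M^p(a)$. They are $0$ otherwise, and identically $0$ in characteristic $0$. The \emph{Ershov degree} of $M$ is its imperfection degree if this is finite, and $\infty$ if not. An embedding $\iota:F\to N$ is \emph{separable} if $N|\iota F$ is.

\begin{fact}[Mac Lane, cf.~{\cite[Section 2]{ans}}]\label{sep}\leavevmode
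\begin{enumerate}[label=\arabic*.]
\item A subfield $F\subseteq M$ is closed under the $\lambda$-functions if and only if $M|F$ is separable. Separable embeddings commute with the $\lambda$-functions.
\item If $M|F$ is separable, a $p$-basis of $F$ and a $p$-basis of $M$ over $F$ together form a $p$-basis of $M$. An embedding that maps a $p$-basis to a $p$-independent set is separable.
\item A relative $p$-basis of a finitely generated separable extension is a separating transcendence basis.
\end{enumerate}
\end{fact}

\subsection{Valuation Theory}

A henselian field $K$ is \emph{separably tame} if $W(K)=1$, and \emph{tame} if it is also perfect. From now on, $M$ and $N$ are non-trivially valued separably tame fields. Their inertia groups have order prime to $p$. We call $M$ \emph{Kaplansky} if $\Gal(Mv)$, or equivalently $\Gal(M)$, has order prime to $p$. By \cite[Theorem 3.10]{k16}, these are the separable-algebraically maximal Kaplansky fields.

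\begin{fact}[Cf.~{\cite[Section 3, Lemma 3.7, Theorem 7.1]{k16}}]\label{tame}\leavevmode
\begin{enumerate}[label=\arabic*.]
\item The group $vM$ is $p$-divisible, $Mv$ is perfect, $M^{\perf}$ is tame, and $M$ is dense in $M^{\perf}$. In particular $R(M^{\perf})=R(M)$.
\item Let $M$ be tame and let $M_0$ be relatively algebraically closed in $M$, with $Mv|M_0v$ algebraic. Then $M_0$ is tame, $M_0v=Mv$, and $vM/vM_0$ is torsion-free.
\item Let $M|M_0$ be an immediate extension of tame fields, and let $N$ be tame and $|M|^+$-saturated. Then every valued field embedding $M_0\to N$ extends to $M$.
\end{enumerate}
\end{fact}

\begin{fact}[Ramification theory, cf.~{\cite[Sections 5.2 and 5.3]{ep}}]\label{ram}
If $K$ is henselian, the map $\Gal(K)\to\Aut(R(K^a)|R(K))$ is surjective with kernel $W(K)$.
\end{fact}

A set $T=T_1\sqcup T_2$ is \emph{standard} over $K$ if the values of $T_1$ are $\Q$-independent over $vK$, and $T_2$ consists of units whose residues are algebraically independent over $Kv$. Then $K(T)$ carries the Gauss valuation, with value group $vK\oplus\bigoplus_{t\in T_1}\mathbb Zv(t)$ and residue field $Kv(\res T_2)$.

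\begin{lemma}\label{basic}
Let $K\subseteq M$, let $T\subseteq M$ be standard over $K$, and let $\iota:K\to N$ induce $\sigma:R(M)\to R(N)$.
\begin{enumerate}[label=\arabic*.]
\item If $t'\in N$ and $\rv t'=\sigma(\rv t)$ for each $t\in T$, then $t\mapsto t'$ extends $\iota$ to an embedding of $K(T)$ inducing $\sigma$.
\item If $K\subseteq L\subseteq M\cap K^u$, then $\iota$ has a unique extension $L\to N$ inducing $\sigma$.
\item If $K$ is defectless, then so is $K(T)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For 1, the elements $t'$ form a standard set over $\iota K$, and $\RV(K(T))^\times$ is generated by $\RV(K)^\times$, $\rv T_1$ and the residue field. Statement 2 follows from the universal property of henselizations and Hensel's Lemma, since $\RV(L)^\times=Lv^\times\cdot\RV(K)^\times$.

For finite $T$, statement 3 is the Generalized Stability Theorem \cite[Theorem 1.1]{k10}. In general, a finite extension of $K(T)^h$ is the base change of an extension of $K(T_0)^h$ of the same degree, for some finite $T_0\subseteq T$. Adjoining the standard set $T\setminus T_0$ changes neither its ramification index nor its inertia degree.
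\end{proof}

For a subfield $F\subseteq M$, we always write $F'$ for \emph{the relative algebraic closure of $F$ in $M^u$}. It is henselian and stable under $\Gal(Mv)$.

\begin{lemma}\label{prime}
The group $vM/vF'$ is torsion-free. If $M$ is perfect, then $F'$ is defectless and $F'v$ is algebraically closed.
\end{lemma}
\begin{proof}
The group $\Gal(F')$ is a quotient of $\Gal(M^u)$, so its order is prime to $p$. If $p>1$, then $vF'$ is $p$-divisible. Indeed, for $c\in F'$ with $0>v(c)\notin p\,vF'$, a root of $Y^p-Y-c$ would generate a separable extension of degree $p$. Let $\ell\ne p$ be a prime and let $c\in F'$ have value in $\ell\,vM$. By Hensel's Lemma $c$ is an $\ell$-th power in $M^u$, hence in $F'$. This proves the first claim.

If $M$ is perfect, then so is $F'$, and all its finite extensions have degree prime to $p$. So $F'$ is defectless by Ostrowski's Lemma, and $F'v$ is perfect. It is separably closed by Hensel's Lemma in $M^u$.
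\end{proof}

\subsection{Coloured Galois Sets}

The group $\RV(M^u)^\times$ is the pushout of $(Mv^s)^\times$ and $\RV(M)^\times$ over $Mv^\times$. Thus it depends only on $R(M)$, and so does the action of $\Gal(Mv)$ on it.

\begin{definition}
A \emph{coloured Galois set} of type $(n,r)$ is a set $Z$ of at most $n$ elements, with a continuous action of $\Gal(Mv)$ and equivariant maps $c_1,\dots,c_r:Z\times Z\to\RV(M^u)$. It is \emph{residual} if the $c_i$ take values in $Mv^s$. An \emph{embedding} is an injective equivariant map preserving the $c_i$. Let $S_{n,r}$ be the set of isomorphism classes, and $S^0_{n,r}$ the set of residual ones.

Let $f\in M[Y]$ and $P=(P_1,\dots,P_r)\in M[Y,Y']^r$ have degrees at most $n$. Let $Z_f$ be the set of roots of $f$ in $M^u$, with $Z_0=\emptyset$. We define $\tau(f;P)\in S_{n,r}$ to be the class of $Z_f$ with the colours $\rv P_i(y,z)$, and $\tau^0(f;P)\in S^0_{n,r}$ to be its class with the colours $\res P_i(y,z)$.
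\end{definition}

These sets are imaginary sorts. A Galois set $Z$ corresponds to the \'etale $Mv$-algebra $A$ of equivariant maps $Z\to Mv^s$, and a residual colour is an element of $A\otimes A$. So $S^0_{n,r}$ is a finite union, over $d\le n$, of quotients of definable subsets of $Mv^{d^3+rd^2}$ by $\mathrm{GL}_d(Mv)$.

A general colour $c$ is coded by at most $n^2$ pairs $(r_l,\varepsilon_l)$. Here the $r_l\in\RV(M)^\times$ have distinct values, the $\varepsilon_l\in A\otimes A$ have disjoint supports, $c=r_l\varepsilon_l$ on the support of $\varepsilon_l$, and $c=0$ elsewhere. Two codes describe the same class if and only if some isomorphism of algebras matches them, up to reordering the pairs and rescaling them by $Mv^\times$. So $S_{n,r}$ is an imaginary sort of $R(M)$.

The maps $\tau$ and $\tau^0$ are uniformly definable in the valued field. Indeed, $M(Z_f)|M$ is unramified of degree at most $n!$, and such extensions are uniformly interpretable. Taking $f=Y$ and $P$ constant recovers $\rv$ and $\res$.

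Let $\sigma:R(M)\to R(N)$ be an embedding. Extending it to the separable closures of the residue fields gives $\sigma^u:R(M^u)\to R(N^u)$, and a homomorphism $\Gal(Nv)\to\Gal(Mv)$, $g\mapsto g^\sigma$, determined by $g\sigma^u=\sigma^ug^\sigma$. The \emph{base change} $\sigma_*Z$ is the set $Z$, with $g$ acting as $g^\sigma$ and with the colours $\sigma^u\circ c_i$. If $w$ codes $Z$, then $\sigma(w)$ codes $\sigma_*Z$. A map $j$ from a $\Gal(Mv)$-stable subset of $M^u$ to $N^u$ is \emph{equivariant} if $jg^\sigma=gj$ for all $g$. Such a map sends elements of $M$ into $N$.

\begin{lemma}\label{transfer}
Let $M|F$ be separable and let $\iota:F\to N$ be an embedding. The following statements are equivalent.
\begin{enumerate}
\item[(b)] For all $f,P$ over $F$, $\sigma_*\tau(f;P)$ embeds in $\tau(\iota f;\iota P)$.
\item[(c)] $\iota$ extends to an equivariant embedding $j:F'\to N^u$ with $\rv\circ j=\sigma^u\circ\rv$.
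\end{enumerate}
The same holds with $\tau^0$ and $\res$ in place of $\tau$ and $\rv$, when $\sigma$ is only given on the residue field.
\end{lemma}
\begin{proof}
Given (c), restrict $j$ to $Z_f$ to get (b).

Assume (b). The field $F'$ is a directed union of $\Gal(Mv)$-stable finite separable extensions $D=F(y)$, and each $D$ has finitely many embeddings in $N^u$ over $\iota$. By compactness, it is enough to fix $D$ and a finite set $\mathcal Q\subseteq F[Y]$, and to find an equivariant $j:D\to N^u$ over $\iota$ with $\rv j(Q(y))=\sigma^u\rv Q(y)$ for all $Q\in\mathcal Q$.

Let $f$ be the minimal polynomial of $y$ over $F$. Write each of the finitely many conjugates $hy$, for $h\in\Gal(Mv)$, as $s(y)$ with $s\in F[Y]$. The ring $F[Y,Y']/(f(Y),f(Y'))$ is a product of fields. So there is $e_s\in F[Y,Y']$ whose value at a pair $(y_1,y_2)$ of roots of $f$ is $1$ if $y_2=s(y_1)$, and $0$ otherwise. The polynomial $\iota e_s$ has the same property for $\iota f$ and $\iota s$.

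Let $P$ list the $e_s$ and the members of $\mathcal Q$, and let $\beta:Z_f\to Z_{\iota f}$ be given by (b). Extend $\iota$ by $j(y)=\beta(y)$. The colours $Q$ give the required leading terms. The colour $e_s$ gives $\beta(hy)=(\iota s)(\beta y)=j(hy)$. Hence $j(g^\sigma y)=\beta(g^\sigma y)=g\beta(y)=gj(y)$, and $j$ is equivariant. The residual case has the same proof.
\end{proof}

The next lemma will allow us to dispense with angular components.

\begin{lemma}\label{noac}
Let $N$ be $\aleph_1$-saturated, and let $\sigma_0:Mv\to Nv$ and $\rho:vM\to vN$ be embeddings. Let $j:F'\to N^u$ be an equivariant embedding with $\res\circ j=\sigma_0^u\circ\res$ on $F'$ and $v\circ j=\rho\circ v$ on $F$. Then $(\sigma_0,\rho)$ extends to an embedding $\sigma:R(M)\to R(N)$ such that $j$ induces $\sigma^u$.
\end{lemma}
\begin{proof}
An element $a$ has non-negative value if and only if $\res a\neq0$ or $\res(1+a)\ne0$. So $j$ is an embedding of valued fields. As $vF'/vF$ is torsion, $v\circ j=\rho\circ v$ on $F'$.

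Let $A\subseteq\RV(M^u)^\times$ consist of the elements with value in $vF'$. The rule $\xi\cdot\rv a\mapsto\sigma_0^u(\xi)\cdot\rv j(a)$, for non-zero $\xi\in Mv^s$ and $a\in F'$, is a well-defined equivariant homomorphism on $A$. It therefore maps $A_0=A\cap\RV(M)$ into $\RV(N)^\times$.

By saturation $Nv^\times$ is pure-injective, so $\RV(N)^\times\cong Nv^\times\times vN$. By Lemma \ref{prime}, $A_0$ is pure in $\RV(M)^\times$. So the first component of our map on $A_0$ extends to $\RV(M)^\times$, and we take $\rho\circ v$ as the second component. This defines $\sigma$. Since $A=(Mv^s)^\times A_0$, the map $\sigma^u$ agrees on $A$ with the rule above.
\end{proof}

\subsection{Model Theory}

Let $\LL_0$ be the three sorted language of valued fields, with the $\lambda$-functions and inversion ($0^{-1}=0$) on the field sort. We use two expansions:
\begin{itemize}
\item $\LL_{\res}$ adds the imaginary sorts $S^0_{n,r}$ of the residue field and the maps $\tau^0$;
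\item $\LL_{\rv}$ adds the sort $\RV$, the map $\rv$, the imaginary sorts $S_{n,r}$ and the maps $\tau$.
\end{itemize}
The imaginary sorts come with their projections from the sets of codes. The maps $\tau$ and $\tau^0$ are functions of the coefficients of $f$ and $P$. All sorts other than the field sort are called \emph{auxiliary}. The theory $\STVF$ of the introduction is understood to contain the definitions of all these symbols.

\section{The Embedding Lemma}

\begin{theorem}[Embedding Lemma]\label{emb}
Let $M,N\models\STVF$, with $N$ being $|M|^+$-saturated. Let $M|F$ be separable, let $\iota:F\to N$ be a separable embedding, and let $\sigma:R(M)\to R(N)$ be an embedding. Then statements \textup{(b)} and \textup{(c)} of Lemma \ref{transfer} are equivalent to:
\begin{enumerate}
\item[(a)] $\iota$ extends to a separable embedding $M\to N$ inducing $\sigma$.
\end{enumerate}
\end{theorem}

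The field $F'$ is defectless when $M$ is perfect, but $F'|F$ may be wildly ramified. The idea is to adjoin generic elements that make this extension unramified. Equivariance is exactly what allows us to map these elements into $N$.

\begin{proof}
Assume (a). By Lemma \ref{basic}.2, the embedding has a unique extension $M^u\to N^u$ inducing $\sigma^u$. Uniqueness makes this extension equivariant, so (c) holds.

Now assume (b) and (c). Consider the following property:
\begin{itemize}
\item[$(*)$] For each finite tuple $a$ from $M$, $\iota$ extends to a ring homomorphism $\varphi:F[a]\to N$ with $\rv\varphi(a_i)=\sigma(\rv a_i)$ for all $i$.
\end{itemize}
For fixed $a$, this is an existential statement about $N$ with parameters in $\iota F\cup\RV(N)$. So it suffices to check it in an elementary extension of $N$. In Steps 1 to 4 we prove $(*)$ when $M$ and $N$ are \emph{perfect}, without assuming any saturation.

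\step{1}{Reductions.} Put $\kappa=|F|+\aleph_0$. Statement (b) persists when $M$, $N$ and $\sigma$ are replaced by ultrapowers, so we may assume that $Mv$ is finite or has cardinality greater than $\kappa$. Take $j$ as in (c). Replace $F$ by $F'\cap M$, and $\iota$ by the restriction of $j$. Now $F'|F$ is Galois, and $\Gal(Mv)\to\Gal(F'|F)$ is surjective.

In Steps 2 and 3 we fix a finite set $T_0\subseteq M$, standard over $F$, and a finite extension $E\subseteq M$ of $F(T_0)$.

\step{2}{There is a $\Gal(Mv)$-stable set $X\subseteq M^u$ of units, with residues algebraically independent over $Ev$, such that the fields $B'=F'(X)$ and $B=B'\cap M$ satisfy $B'\subseteq B^u$. Moreover, $\iota$ extends to an embedding $B\to N$ inducing $\sigma$.}

If $Mv$ is finite, take $X=\emptyset$. Then $B'v=Mv^s$ by Lemma \ref{prime}, and $\Gal(Mv)$ acts faithfully on this field.

Otherwise, let $D$ range over the finite Galois subextensions of $F'|F$. The extension $MD|M$ is unramified, with group $H_D\cong\Gal(D|F)$. Choose a basis $(\omega_{D,i})_i$ of $(MD)v$ over $Mv$. The field $k_0$ generated by $Ev$ and all conjugates of all the $\omega_{D,i}$ has cardinality at most $\kappa$. So we can choose elements $\xi_{D,i}\in Mv$ that are jointly algebraically independent over $k_0$. Let $x_D\in MD$ have residue $\sum_i\xi_{D,i}\omega_{D,i}$, and let $X$ consist of all the $hx_D$ with $h\in H_D$. Each matrix $(h\omega_{D,i})_{h,i}$ is invertible, so the residues of the $hx_D$ are distinct and algebraically independent over $k_0$. An element of $\Gal(Mv)$ that fixes $\res x_D$ is therefore trivial on $MD$.

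In both cases, an element of $\Gal(Mv)$ that is trivial on $B'v$ is trivial on $B'$. The extension $B'|B$ is Galois, and its group is the image of $\Gal(Mv)$. So its inertia group is trivial, that is, $B'\subseteq B^u$.

Let $\Gal(Nv)$ act on $X$ through $g\mapsto g^\sigma$. Pick $x$ in each orbit, with stabilizer $U$. The element $\sigma^u(\res x)$ is fixed by $U$, so it has a lift $x'$ in the fixed field of $U$ in $N^u$. Put $(g^\sigma x)'=gx'$. By Lemma \ref{basic}.1, the map $x\mapsto x'$ extends $j$ to an embedding $B'\to N^u$ inducing $\sigma^u$. It is equivariant by construction, so it maps $B$ into $N$.

\step{3}{$\iota$ extends to an embedding $E\to N$ inducing $\sigma$.} We have $vB=vB'=vF'$, and $T_0$ is standard over $B$ by the choice of $X$. Since $EB|B(T_0)$ is finite, $v(EB)/vB$ and $(EB)v|Bv$ are finitely generated. The rank of the former and the transcendence degree of the latter add up to $|T_0|$.

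The group $v(EB)/vB$ is torsion-free by Lemma \ref{prime}. As $F'v$ is perfect, $(EB')v=(EF')v(\res X)$ is separable over $B'v=F'v(\res X)$. The latter is separable over $Bv$ by Step 2. Hence $(EB)v|Bv$ is separable. So there is $T\subseteq EB$, standard over $B$, such that $EB|B(T)$ is finite, $v(EB)=vB(T)$, and $(EB)v|B(T)v$ is separable.

Since $EB'\subseteq(EB)^u$, the finite extension $EB'|B'(T)$ also has ramification index $1$ and separable residue extension. The field $B'(T)=F'(X\cup T)$ is defectless by Lemmas \ref{prime} and \ref{basic}.3. Consequently
\[EB\subseteq EB'\subseteq B'(T)^u=B(T)^u.\]
By statements 1 and 2 of Lemma \ref{basic}, the embedding of $B$ extends to $B(T)$ and then to $EB$, still inducing $\sigma$.

\step{4}{Property $(*)$ holds.} Let $M_0$ be the relative algebraic closure in $M$ of the field generated over $F$ by a maximal standard set. Each finite subset of $M_0$ lies in a field $E$ as above. By Step 3 and compactness, $\iota$ extends to an embedding, inducing $\sigma$, of $M_0$ in an $|M|^+$-saturated $N^*\succeq N$. By maximality, $Mv|M_0v$ is algebraic and $vM/vM_0$ is torsion. So $M_0$ is tame and $M|M_0$ is immediate, by Fact \ref{tame}.2. By Fact \ref{tame}.3 the embedding extends to $M$. It induces $\sigma$, because $R(M)=R(M_0)$.

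\step{5}{Statement \textup{(a)} holds.} We return to the fields of the theorem. In characteristic $0$, (a) follows from $(*)$ and the saturation of $N$. Suppose the characteristic is $p$. The embedding $j$ extends to the perfect hulls. It still satisfies (c) there, since $p$-th roots are unique in $\RV$. So $(*)$ holds for $F^{\perf}$, $M^{\perf}$ and $N^{\perf}$.

Fix a $p$-basis of $M$ over $F$. Let $a$ be a finite tuple from $M$, and let $b\subseteq a$ be part of this $p$-basis. By saturation and Fact \ref{sep}.2, it is enough to find $\varphi:F[a]\to N$ as in $(*)$ such that $\varphi(b)$ is $p$-independent over $\iota F$. We identify $F$ with $\iota F$.

Extend $b$ to a $p$-basis $t$ of $F(a)$ over $F$. By Fact \ref{sep}.3, $F(a)=F(t,c)$, where $c$ is a simple root of $H(t,C)$ for an irreducible polynomial $H$ over $F$. Write $a_i=A_i(t,c)/Q(t)$ with polynomials over $F$. By $(*)$, some point $(t_0,c_0)$ over $N^{\perf}$ satisfies
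\[H=0,\qquad Q\cdot\partial H/\partial C\ne0,\qquad \rv(A_i/Q)=\sigma(\rv a_i)\ \text{ whenever }a_i\neq0.\]
All these conditions but the first are open. By Hensel's Lemma, every $t'$ in a small polydisc around $t_0$ extends to a solution $(t',c')$ over $N^{\perf}$. By density, this polydisc contains a polydisc of $N$.

The imperfection degree of $N$ over $F$ is at least $|b|$. For finite Ershov degree this follows from Fact \ref{sep}.2, and for infinite Ershov degree it follows from saturation. A proper subfield of $N$ contains no ball. So we can choose $t'$ in $N$, one coordinate at a time, with the coordinates corresponding to $b$ being $p$-independent over $F$. Then $c'$ is both separable and purely inseparable over $N$, so $c'\in N$. The map $(t,c)\mapsto(t',c')$ defines the required $\varphi$.
\end{proof}

We now express the obstruction as a cohomology class. Since $\RV(N^a)^\times$ is divisible, $\sigma$ extends to an embedding $\sigma^a:R(M^a)\to R(N^a)$, which we fix.

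Let $K\subseteq M$ be henselian. The image of an embedding $R(K^a)\to R(N^a)$ is determined by the image of $R(K)$: one takes the algebraic closure of the residue field, and then all roots in $\RV$. So by Fact \ref{ram}, two such embeddings that agree on $R(K)$ differ by an element of $\Gal(K)$, unique modulo $W(K)$. This has two consequences.
\begin{itemize}
\item As $W(M)=1$, the equation $g\sigma^a=\sigma^ag^\sigma$ defines a continuous homomorphism $\Gal(N)\to\Gal(M)$.
\item An embedding $K\to N$ inducing $\sigma$ has an extension $K^a\to N^a$ inducing $\sigma^a$, unique up to $W(K)$.
\end{itemize}
Suppose that $F$ is henselian and that $\iota$ induces $\sigma$. Choose such an extension $j:F^a\to N^a$ and put
\begin{equation}\label{cocycle}
z(g)=(j^{-1}gj)\,(g^\sigma|_{F^a})^{-1}\in W(F)\qquad(g\in\Gal(N)).
\end{equation}
This is a cocycle for the action of $g$ on $W(F)$ by conjugation with $g^\sigma|_{F^a}$. Varying $j$ gives exactly the cohomologous cocycles.

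\begin{proposition}\label{coh}
Let $M,N\models\STVF$, let $F$ be henselian with $M|F$ separable, and let $\iota$ be separable and induce $\sigma$. Then \textup{(b)} holds if and only if the class of $z$ in $H^1(\Gal(N),W(F))$ is trivial.
\end{proposition}
\begin{proof}
If the class is trivial, choose $j$ with $jg^\sigma=gj$ for all $g$. The inertia group of $N$ maps into that of $M$, so it fixes $j(F')$. As $j(F')$ is separable over $N$, it lies in $N^u$. So (c) holds.

Conversely, assume (b). Theorem \ref{emb} extends $\iota$ to an embedding, inducing $\sigma$, of $M$ in some $N^*\succeq N$. This has a unique extension to $M^a$ inducing $\sigma^a$, which is $\Gal(N^*)$-equivariant by uniqueness. Restrict it to $F^a$, and use that $\Gal(N^*)\to\Gal(N)$ is surjective.
\end{proof}

\begin{corollary}\label{kapemb}
In Theorem \ref{emb}, suppose that $N$ is Kaplansky. Then \textup{(a)} holds as soon as $\iota$ induces $\sigma$.
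\end{corollary}
\begin{proof}
Replace $F$ by $F^h$. The order of $\Gal(N)$ is prime to $p$ and $W(F)$ is pro-$p$. So $H^1(\Gal(N),W(F))$ is trivial by the profinite Schur--Zassenhaus Theorem.
\end{proof}

\section{Relative Quantifier Elimination}

\begin{theorem}\label{qe}
The theory $\STVF$ resplendently eliminates field quantifiers in $\LL_{\res}$ and in $\LL_{\rv}$.

In particular, let $x,y,z$ be variables of the field, residue field and value group sorts, and expand the last two sorts separately in any way. Then every formula $\Phi(x,y,z)$ is equivalent, modulo $\STVF$, to a boolean combination of the following formulas:
\begin{enumerate}[label=\arabic*.]
\item $t(x)=0$,
\item $\theta(\tau^0(t_1(x)),\dots,\tau^0(t_n(x)),y)$, where $\theta$ is a formula of the residue field and its sorts $S^0$,
\item $\psi(v(t_1(x)),\dots,v(t_n(x)),z)$, where $\psi$ is a formula of the value group,
\end{enumerate}
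where $t$ and the $t_i$ are terms, or tuples of terms, of the field sort.
\end{theorem}
\begin{proof}
Expand the auxiliary sorts arbitrarily, and add a predicate for each formula of the expanded auxiliary structure. Let $M,N$ be models, with $N$ being $|M|^+$-saturated. By the usual test, we must extend any embedding of a substructure of $M$ in $N$ to all of $M$.

On the field sort we are given an embedding $\iota:F\to N$, and both $M|F$ and $\iota$ are separable by Fact \ref{sep}.1. On the auxiliary sorts we are given a partial elementary map. By saturation it extends to an elementary embedding of all the auxiliary sorts of $M$.

In $\LL_{\rv}$ this is an embedding $\sigma$ of $R(M)$, acting as $\sigma_*$ on the $S_{n,r}$. Since the given embedding commutes with $\tau$, statement (b) holds. In $\LL_{\res}$ it is a pair $(\sigma_0,\rho)$. The residual case of Lemma \ref{transfer} and Lemma \ref{noac} extend this pair to some $\sigma$ satisfying (c). In both cases, Theorem \ref{emb} gives a separable embedding $M\to N$ that extends $\iota$ and induces $\sigma$. It commutes with the $\lambda$-functions.

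It remains to see that it commutes with $\tau$ and $\tau^0$. Regard $M^u$ as a subfield of $N^u$, and let $y\in N^u$ be algebraic over $M$. Then $M^u(y)|M^u$ is separable, hence tame, and has trivial residue extension. The value group of $M^u(y)$ lies in $vN$ and is torsion over $vM$, so it equals $vM$ because $vM\preceq vN$. Hence $y\in M^u$. So a polynomial over $M$ has the same roots in $M^u$ and in $N^u$, and $\tau$ and $\tau^0$ computed in $N$ are the base changes of those computed in $M$.
\end{proof}

Let $\LL_{\rv}^-$ be $\LL_{\rv}$ without the maps $\tau$ and the sorts $S_{n,r}$.

\begin{corollary}\label{kapl}
The theory of Kaplansky models of $\STVF$ resplendently eliminates field quantifiers in $\LL_{\rv}^-$. If $M\models\STVF$ is not Kaplansky, then its theory does not eliminate field quantifiers in $\LL_{\rv}^-$, whatever structure is added to the auxiliary sorts.
\end{corollary}
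\begin{proof}
For the first claim, repeat the previous proof with Corollary \ref{kapemb}.

For the second, assume that $M$ is $\aleph_1$-saturated. By a theorem of Whaples (cf.~\cite[Theorem 5]{k06}), there are an additive polynomial $\bar P=\sum_{i\le d}\alpha_iY^{p^i}$ over $Mv$, with $\alpha_d\ne0$, and an element $\alpha\in Mv\setminus\bar P(Mv)$. Let $M_\infty$ be the largest perfect subfield of $M$. By saturation, $\RV(M_\infty)=\RV(M)$. Lift the $\alpha_i$ and $\alpha$ to integral elements $a_i,a\in M_\infty$. Let $F$ be the field they generate, and put $P=\sum a_iY^{p^i}$.

Choose $y\in M_\infty$ such that $-v(y)$ is positive and smaller than every positive element of $\Q\otimes vF$. Put $c=P(y)$ and $c'=c+a$. Each of $c$ and $c'$ is standard over $F$, and $\rv c=\rv c'$. So $c\mapsto c'$ gives an isomorphism $F(c)^{\perf}\to F(c')^{\perf}$ over $F$ that induces the identity on leading terms. Hence $c$ and $c'$ satisfy the same formulas over $F$ without field quantifiers.

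We have $c\in P(M)$. Suppose that $c'=P(y')$ with $y'\in M$. Then $v(y')=v(y)$. The element $P(y'-y)-P(y')+P(y)$ lies in $p\,\OO_M[y,y']$, so it has positive value by the choice of $y$. Therefore $y'-y\in\OO_M$ and $\bar P(\res(y'-y))=\alpha$, a contradiction.
\end{proof}

\begin{remark}
An angular component is a splitting $\RV^\times\cong Mv^\times\times vM$, hence an expansion of the auxiliary sorts. After passing from a $\lambda$-closed subring to its fraction field, Corollaries \ref{kapemb} and \ref{kapl} thus give the two main theorems of \cite{sm}. They also show that the elimination in \cite{sm} fails for every other model of $\STVF$.
\end{remark}

Call a formula \emph{algebraic} if it has the form
\[\exists y\,\big(f(x,y)=0\wedge\theta(\rv P_1(x,y),\dots,\rv P_r(x,y),\xi)\big).\]
Here $f$ and the $P_i$ are polynomials in $y$ whose coefficients are terms in $x$, the polynomial $f$ is monic, and $\theta$ is a formula of the leading term structure. Write $\wp(y)=y^p-y$.

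\begin{proposition}\label{roots}
Let $M\models\STVF$ be tame of characteristic $p$, with $Mv/\wp(Mv)$ infinite. Then the formula
\[\Phi(x,\xi):\quad\exists y\,\big(v(x-\wp(y))\ge0\wedge\res(x-\wp(y))=\xi\big)\]
is not equivalent in $M$ to a boolean combination of algebraic formulas.
\end{proposition}
\begin{proof}
Assume that $M$ is $(2^{\aleph_0})^+$-saturated, and take $c\in\wp(M)$ of negative value. Let $A$ consist of $0$ and the elements of $\RV(M)^\times$ having a positive power in $\rv(c)^{\mathbb Z}$. This set is countable. For every $a\in\OO_M$, it contains the leading term of each element of $M$ algebraic over $\F_p(c+a)$.

There are more than $2^{\aleph_0}$ cosets of $\wp(Mv)$. So some $\xi_1,\xi_2\in Mv$ in different cosets have the same type over $A$ in $R(M)$. Let $a$ lift $\xi_1$. Then $(c+a,\xi_1)$ and $(c+a,\xi_2)$ satisfy the same algebraic formulas. But $\Phi(c+a,\xi)$ defines the coset $\xi_1+\wp(Mv)$.
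\end{proof}

\section{Ax-Kochen-Ershov Principles}

Theorem \ref{qe} immediately gives the following principle, over a base that need not be defectless.

\begin{corollary}\label{ake}
Let $M,N\models\STVF$ be separable extensions of a common subfield $F$. Then $M\equiv_FN$ if and only if both of the following hold:
\begin{enumerate}[label=\arabic*.]
\item $vM\equiv vN$, with constants for the values of the elements of $F$;
\item $Mv\equiv Nv$, with constants for the imaginaries $\tau^0(f;P)$, where $f$ and $P$ are over $F$.
\end{enumerate}
\end{corollary}

Taking $F=\Q$, the theory of a tame field of mixed characteristic is determined by that of $(vM,v(p))$ and that of the residue field with countably many imaginary constants. Without such constants this is false, cf.~\cite{ak,kd}.

We next determine all the possibilities. If $M$ is tame and $p>1$, the Sylow $p$-subgroups of $G=\Gal(M)$ are isomorphic to those of $\Gal(Mv)$. So $\mathrm{cd}_p\,G\le1$, and every extension of $G$ by a pro-$p$ group splits, cf.~\cite[I.3.4 and II.2.2]{ser}. Consequently:
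\begin{equation}\label{lift}
\text{cocycles of $G$ lift along $G$-equivariant surjections of pro-$p$ groups.}
\end{equation}

\begin{theorem}[Classification]\label{class}
Let $M$ be tame, let $G=\Gal(M)$, and let $F\subseteq M$ be perfect and henselian. Consider the pairs $(N,\sigma)$, where $N$ is a tame extension of $F$ and $\sigma:R(M)\to R(N)$ is an isomorphism over $R(F)$. Formula \eqref{cocycle} gives a bijection between these pairs, up to elementary equivalence over $F\cup R(M)$, and the set $H^1(G,W(F))$.
\end{theorem}
\begin{proof}
A choice of $\sigma^a$ identifies $\Gal(N)$ with $G$, so \eqref{cocycle} gives a cocycle of $G$. Take two pairs, with such choices. By Proposition \ref{coh}, their cocycles are cohomologous if and only if (b) holds for $\sigma_2\sigma_1^{-1}$ and for its inverse. This says that the values of $\tau$ on $F$ correspond. By Theorem \ref{qe}, it is the same as elementary equivalence over $F\cup R(M)$. So the map is well defined and injective.

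For surjectivity, let $T\subseteq M$ be a maximal standard set over $F$, and put $K=F(T)^h$. Then $R(K^a)=R(M^a)$. We claim that the restriction $W(K)\to W(F)$ is surjective, that is, $K^t\cap F^s=F^t$. Let $L|F^t$ be a finite subextension of $K^t\cap F^s$. The tame extension $L(T)^h|F^t(T)^h$ has $p$-power ramification index and purely inseparable residue extension, so it is trivial. On the other hand, the valuation of $F^t(T)$ extends uniquely to $L(T)$, so this extension has degree $[L:F^t]$. Thus $L=F^t$, as claimed.

Given a cocycle $z$ with values in $W(F)$, use \eqref{lift} to lift it to a cocycle $\tilde z$ with values in $W(K)$. Then $g\mapsto\tilde z(g)\,g|_{K^a}$ is a continuous homomorphism $G\to\Gal(K)$, under which $G$ acts on $R(K^a)=R(M^a)$ in the original way. That action is faithful, so the homomorphism is injective and its image meets $W(K)$ trivially. The fixed field $N\subseteq K^a$ of the image is therefore tame.

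The leading term structure of a tame field is the fixed part of that of its algebraic closure, by Facts \ref{tame}.1 and \ref{ram}. Hence $R(N)=R(M)$, and the pair $(N,\mathrm{id})$ has cocycle $z$.
\end{proof}

We finish with the transfer of $\NTP$. An \emph{inp-pattern} of depth $n$ is an array of formulas $\varphi_i(x,b_{ij})$, with $i<n$ and $j$ in an infinite set, such that row $i$ is $m_i$-inconsistent for some $m_i$ and every path through the rows is consistent. A theory is $\NTP$ if no single formula, with a fixed $m$, has patterns of every depth. It is enough to test this for a single variable $x$, cf.~\cite{che}. A structure is \emph{inp-minimal} if it has no pattern of depth $2$ in one variable. As in \cite{che,ch}, we reduce to $\RV$; the new ingredient is the gluing argument of Lemma \ref{glue}.

For the rest of the section, $M$ is tame and sufficiently saturated, $Mv$ is $\NTP$, and $G=\Gal(M)$. A \emph{ball} is a set $\{x\in M:v(x-a)>\gamma\}$ with $a\in M$ and $\gamma\in vM$.

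\begin{lemma}\label{finite}
If $G$ acts continuously on a finite $p$-group $V$, there are only finitely many cocycles $G\to V$.
\end{lemma}
\begin{proof}
Assume $p>1$. Let $G_1$ be an open subgroup acting trivially, and let $\ell$ be the residue field of its fixed field. A cocycle is determined by finitely many values together with its restriction to $G_1$. This restriction is a homomorphism, and it factors through the maximal pro-$p$ quotient of $\Gal(\ell)$. The field $\ell$ is $\NTP$, so it has finitely many Artin--Schreier extensions by \cite[Theorem 3.1]{cks}. Hence that quotient is finitely generated.
\end{proof}

\begin{lemma}\label{glue}
Let $\Omega\preceq M$, and let $X_j=\varphi(M,b_j)\subseteq M$ with $b_j$ in $\Omega$, for $j<\omega$. Suppose that some ball disjoint from $\Omega$ meets every $X_j$. Then for each $m$, some $m$ of the sets $X_j$ have a common point.
\end{lemma}
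\begin{proof}
Choose $a_j\in X_j$ in the ball. Then $\rv(a_j-c)=\rv(a_0-c)$ for all $c\in\Omega$. We claim that $a_0\mapsto a_j$ defines an isomorphism $\Omega(a_0)\to\Omega(a_j)$ over $\Omega$ that induces the identity on leading terms.

If $v(a_0-\Omega)$ has no maximum, then $a_0$ and $a_j$ are pseudo-limits of one pseudo-Cauchy sequence of $\Omega$ without pseudo-limit in $\Omega$. As $\Omega$ is algebraically maximal, this sequence has transcendental type, and the claim follows from \cite[Theorems 2 and 3]{kap}. If the maximum is attained at $c$, then $\rv(a_0-c)\notin\RV(\Omega)$. As $R(\Omega)\preceq R(M)$, some $\Omega$-multiple of $a_0-c$ is standard over $\Omega$, and Lemma \ref{basic}.1 applies.

Let $E=(\Omega(a_0)^{\perf})^h$ and $W=W(E)$. By the claim, each map $a_0\mapsto a_j$ makes $M$ a tame extension of $E$ as in Theorem \ref{class}, with $\sigma=\mathrm{id}$. Let $z_j:G\to W$ be the associated cocycle.

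Let $N$ be any tame extension of $E$ as in Theorem \ref{class}, with cocycle $z$. By Theorem \ref{qe}, the truth of $\varphi(a_0,b_j)$ in $N$ depends only on finitely many values $\tau(f;P)$, with $f,P$ over $E$. Their number and degrees are bounded independently of $j$. Let $W_j\le W$ be the subgroup fixing all roots of these polynomials $f$. It is open, normal, $G$-stable and of bounded index. The values $\tau(f;P)$ in $N$ are determined by the action $g\mapsto z(g)g$ of $G$ on these roots. Therefore
\begin{equation}\label{depends}
z\equiv z_j\pmod{W_j}\quad\Longrightarrow\quad N\models\varphi(a_0,b_j).
\end{equation}

Among the $G$-stable open normal subgroups of $W$ containing $W_j$ for infinitely many $j$, choose one, $U$, of largest index. Keep only the $j$ with $W_j\subseteq U$. By Lemma \ref{finite}, we may also assume that all the $z_j$ agree modulo $U$.

Suppose that $j_1,\dots,j_l$ have been chosen, with $l\geq1$, and put $V=W_{j_1}\cap\dots\cap W_{j_l}$. Only finitely many subgroups lie between $V$ and $U$. So by the choice of $U$, we have $VW_j=U$ for all but finitely many $j$. Take a new such $j$ as $j_{l+1}$. Then
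\[W/(V\cap W_j)=W/V\times_{W/U}W/W_j.\]
By induction, there is a cocycle with values in $W/(W_{j_1}\cap\dots\cap W_{j_m})$ that agrees with $z_{j_i}$ modulo $W_{j_i}$ for every $i\le m$. Lift it to $W$ by \eqref{lift}, and realize it in a tame field $N$ by Theorem \ref{class}. By \eqref{depends}, $a_0$ satisfies all the $\varphi(x,b_{j_i})$ in $N$. Since $R(\Omega)\preceq R(N)$, we have $\Omega\preceq N$ by Theorem \ref{qe} and the last paragraph of its proof. So these formulas have a common solution in $\Omega$.
\end{proof}

Fix a countable expansion of $M$ with Skolem functions, again sufficiently saturated.

\begin{lemma}\label{pierce}
Let $(b_j)_{j\in\Q}$ be indiscernible in the expansion. Suppose that $\varphi$ is a formula of the valued field and that the sets $X_j=\varphi(M,b_j)\subseteq M$ have empty intersection. Then there are $m$ and a finite set $C$, given by Skolem terms in the $b_j$ with $j\notin(0,1)$, such that every ball meeting $m$ of the $X_j$ with $j\in(0,1)$ meets $C$.
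\end{lemma}
\begin{proof}
Let $\Omega$ be the Skolem hull of the sequence. By saturation and indiscernibility, the family $(X_j)$ is $m_0$-inconsistent for some $m_0$. So by Lemma \ref{glue}, every ball meeting all the $X_j$ meets $\Omega$. By saturation, there are a finite $J\subseteq\Q$ and Skolem terms $t_1,\dots,t_s$ such that every ball meeting $X_j$ for all $j\in J$ contains some $t_l(b_J)$. By indiscernibility, this holds for every $J$ of the same size $d$.

Fix $J_-<0$ and $J_+>1$ of size $d$. Let $C$ consist of the elements $t_l(b_{J_\pm})$, and let $m=(s+1)d$. Suppose that a ball $D$ meets $m$ of the $X_j$ with $j\in(0,1)$. Split these indices into $s+1$ consecutive blocks of size $d$. Then $D$ contains $c=t_l(b_J)$ and $c'=t_l(b_{J'})$ for some $l$ and two blocks $J<J'$. Put $c_\pm=t_l(b_{J_\pm})$. If $v(c'-c_+)\ge v(c-c')$, then $c_+\in D$. Otherwise indiscernibility gives $v(c_--c)>v(c-c')$, so $c_-\in D$.
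\end{proof}

\begin{theorem}\label{ntp}
A tame valued field is $\NTP$ if and only if its residue field is. In that case, each inp-pattern of finite depth in one field variable yields one of the same depth in one $\RV$-variable of the leading term structure. In particular, $\F_q(\!(t^{\Q})\!)$ is inp-minimal.
\end{theorem}
\begin{proof}
The residue field is interpretable, which gives one direction, and the trivially valued case is clear. So let $M$ be as above. Take an inp-pattern $X_{ij}=\varphi_i(M,b_{ij})$ of depth $n$ in one field variable. We may assume that its rows are indexed by $\Q$ and mutually indiscernible in the Skolem expansion.

Let $m_i$ and $C_i$ be given by Lemma \ref{pierce} for row $i$, and put $C=\bigcup_iC_i$. Restrict to $j\in(0,1)$. The rows are now mutually indiscernible over $C$. Take $a\in\bigcap_iX_{i,1/2}$. Then $a\notin C$, since the rows are inconsistent. Choose $c\in C$ maximizing $v(a-c)$. For $r\in\RV(M)^\times$, let $D_r$ be the ball $\{x:\rv(x-c)=r\}$, and let $\psi_{ij}(r)$ say:
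\[r\neq0,\qquad D_r\cap X_{ij}\ne\emptyset,\qquad D_r\cap C_i=\emptyset.\]
Row $i$ of this array is $m_i$-inconsistent by Lemma \ref{pierce}. The element $\rv(a-c)$ satisfies every $\psi_{i,1/2}$, by the choice of $c$. So all paths are consistent, by mutual indiscernibility. By Theorem \ref{qe}, $\psi_{ij}$ is equivalent, uniformly in its parameters, to a formula of $R(M)$ whose parameters are values of $\rv$ and $\tau$. This is the required pattern.

Suppose that $M$ is not $\NTP$. Then there is a pattern of infinite depth whose rows use one formula and have one type in the Skolem expansion. Applying the construction to its first $n$ rows, the resulting formula and the bound $m_i$ depend on neither $i$ nor $n$. So $R(M)$ is not $\NTP$. But the sequence defining $R(M)$ splits by saturation, so $R(M)$ is interpretable in the disjoint union of $Mv$ and $vM$. The former is $\NTP$ and the latter is NIP by \cite{gs}, a contradiction.

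Finally, the $\RV$ sort of $\F_q(\!(t^{\Q})\!)$ consists of $0$ and finitely many copies of the o-minimal structure $(\Q,+,<)$. So it has no inp-pattern of depth $2$.
\end{proof}

\end{document}
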